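# The Fefferman–Phong inequality in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a real symbol $F$ describing $n$ interacting sites, with bounded interaction strength at each site. We prove that its Weyl quantization is bounded below by $\inf F-Cnh^2$, where $C$ is independent of $n$ and of $0<h\le 1$. No convexity or nondegeneracy is assumed, and the interaction terms need not have a common minimum. Both exponents are optimal. As an application, the spin length $S+1$ in Lieb's lower bound for the ground state energy of a quantum spin system is replaced by the optimal value $S+\frac12$, with an error $O(S^{-2})$ per site.

## 1. Statement of results.

For a real symbol $F$ on $\mathbb R^{2n}$ with bounded derivatives, the inequality of Fefferman and Phong [F-P] states that $Op_h^{weyl}(F)\ge \inf F-Ch^2$. It gains one power of $h$ over the sharp Gårding inequality. The proofs in [F-P], [HO], [BO], [T], [L-M] and [BOU] rest on an induction on the dimension, either directly or through a decomposition into squares, and they do not track the dependence of $C$ on $n$.

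In large dimension, operator norms are estimated by Amour, Jager and Nourrigat [A-J-N], and Weyl compositions by Amour and Nourrigat [A-N]. These works use the class $S_m(M,\rho,\delta)$ of functions $G$ whose derivatives with all $\alpha_j,\beta_j\le m$ are continuous and satisfy $|\partial_x^\alpha\partial_\xi^\beta G|\le M\prod_j\rho_j^{\alpha_j}\delta_j^{\beta_j}$. Theorem 1.1 of [A-J-N] states that, if $G\in S_2(M,\rho,\delta)$ and $0<h\rho_j\delta_j\le1$ for all $j$, then

$$\|Op_h^{weyl}(G)\|\le M\prod_{j\le n}(1+81\pi h\rho_j\delta_j).\tag{1.1}$$

Gårding inequalities in this framework, with an error of first order in $h$, are due to Lascar and Nourrigat [L-N] and to Jager [J].

When all the sites play the same role, these estimates are uniform as long as $nh$ is bounded. Our subject is the thermodynamic limit, studied for pseudodifferential Hamiltonians in [N-R]. There $h$ is fixed, $n$ tends to infinity, and $F$ is a sum of local interactions, so an error is acceptable only if it is proportional to $n$.

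The anti-Wick quantization gives the lower bound $\inf F-Cnh$. Applying the Fefferman–Phong inequality to each interaction gives an error $Cnh^2$, but it replaces $\inf F$ by the sum of the infima of the interactions. This loses an amount of order $n$ when the interactions compete. We show that one can keep both $\inf F$ and the error $Cnh^2$.

Throughout, $K$ denotes universal positive constants, which may change from line to line. Inequalities between pseudodifferential operators are understood as inequalities between quadratic forms on $\mathcal S(\mathbb R^n)$. We write $|U|$ for the Euclidean norm on $\mathbb R^{2n}$, and

$$\|U\|=\Big(\sum_{i\le 2n}U_i^4\Big)^{1/4}.$$

**Definition 1.1.** *For $M>0$, $\mathcal L(M)$ is the set of real functions $F\in C^4(\mathbb R^{2n})$ such that, for all $X$ and $U$,*

$$|d^4F(X)(U,U,U,U)|\le M\|U\|^4.\tag{1.2}$$

Nothing is required of the derivatives of order at most three. The use of $\ell^p$ norms to express locality goes back to Sjöstrand [SJ]. Below, $Op_h^{AW}(G)=Op_h^{weyl}(e^{\frac h4\Delta}G)$ is the anti-Wick operator with symbol $G$.

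**Theorem 1.2.** *There is a universal constant $K$ such that, for all $n\ge1$, all $h>0$ and all $F\in\mathcal L(M)$ bounded from below,*

$$Op_h^{AW}\Big(F-\frac h4\Delta F\Big)\ge\inf F-KMnh^2.\tag{1.3}$$

*If moreover $Op_h^{weyl}(\Delta^2F)$ is bounded, then*

$$Op_h^{weyl}(F)\ge\inf F-KMnh^2-\frac{h^2}{32}\|Op_h^{weyl}(\Delta^2F)\|.\tag{1.4}$$

Passing through the corrected anti-Wick operator in (1.3) is a device of Lerner and Morimoto [L-M]. For a sum of interactions, the last term in (1.4) is also $O(nh^2)$, and we get the following result.

**Theorem 1.3.** *Let $0<h\le1$. Let $F=\sum_EF_E$ be bounded from below, where $E$ runs over the nonempty subsets of $\{1,\dots,n\}$ and $F_E$ is a real function of the variables $(x_j,\xi_j)$, $j\in E$. Assume that each partial derivative of order four of $F_E$ belongs to $S_2(M_E,1,1)$, and set*

$$M=\max_{j\le n}\sum_{E\ni j}|E|^3(1+81\pi h)^{|E|}M_E.$$

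*Then*

$$Op_h^{weyl}(F)\ge\inf F-KMnh^2.\tag{1.5}$$

This applies, with $M$ bounded independently of $n$, to uniformly smooth interactions of finite range on a lattice, to summable pair interactions and to mean field Hamiltonians.

We turn to spin systems. For $\omega=(\omega_1,\dots,\omega_n)\in(\mathbb R^3)^n$, a *monomial* is a product $\omega^a=\prod_{j\in E_a}\omega_j^{\alpha_j}$, where $E_a\ne\emptyset$ and $\alpha_j\in\{1,2,3\}$ labels a component of $\omega_j$. We set $|a|=|E_a|$. Let $\mathbf S_1,\dots,\mathbf S_n$ be the spin operators on $(\mathbb C^{2S+1})^{\otimes n}$, with $S\in\{\frac12,1,\frac32,\dots\}$.

For a real combination $\mathcal H=\sum_ac_a\omega^a$, let $\min\mathcal H$ be its minimum on the product of the unit spheres. Lieb [LI] proved that $\mathcal H(\mathbf S/(S+1))\ge\min\mathcal H$.

**Theorem 1.4.** *Set $\widehat\omega_j=\mathbf S_j/(S+\frac12)$.*

*(i) With $M=\max_j\sum_{a:\,j\in E_a}|a|^3|c_a|$, one has*

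$$\mathcal H(\widehat\omega)\ge\min\mathcal H-KM\frac n{S^2}.\tag{1.6}$$

*(ii) Let $\varrho$ be a density matrix invariant under a transitive group of permutations of the sites, for instance the translations of a periodic box. There is an invariant probability measure $\mu$ on the product of the unit spheres such that, for all monomials,*

$$\Big|\mathrm{Tr}(\varrho\,\widehat\omega^a)-\int\omega^a\,d\mu\Big|\le K\frac{|a|^4}{S^2}.\tag{1.7}$$

For pair interactions, Lieb's bounds place the lowest eigenvalue of $\mathcal H(\mathbf S)$ between $(S+1)^2\min\mathcal H$ and $S^2\min\mathcal H$. By (1.6), the lower bound may be replaced by $(S+\frac12)^2\min\mathcal H-KMn$, whatever the frustration or the disorder.

**Proposition 1.5.** *(i) The error $nh^2$ in (1.5) cannot be improved.*

*(ii) Inequality (1.6) is false if $S+\frac12$ is replaced by $S+c$ with a fixed $c<\frac12$.*

*(iii) The norm in (1.2) cannot be replaced by the Euclidean one. There is $c>0$ such that, for all large $n$, some polynomial $F\ge0$ of degree four and some unit vector $u\in\mathcal S(\mathbb R^n)$ satisfy*

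$$|d^4F(U,U,U,U)|\le|U|^4\ \text{ for all }U,\qquad\langle Op_1^{weyl}(F)u,u\rangle\le-cn^2.$$

The proof of Theorem 1.2 works on the state rather than on the symbol. Starting from a regularization of the Husimi function (Section 2), we construct random points of the phase space. Up to $O(nh^2)$, the energy of the state is the mean value of $F$ at these points plus one term containing $d^3F$ (Section 3). The positivity of $F-\inf F$ controls $d^3F$ pointwise, and an inequality for symmetric tensors turns this control into a bound with the right power of $n$ (Section 4). The cubic term is then absorbed by the mean value of $F$ (Section 5). Sections 6 and 7 prove the remaining statements.

## 2. The regularized Husimi function.

After a dilation of the variables and an affine change of $F$, it is enough to prove (1.3) when

$$h=2,\qquad M=1,\qquad\inf F=0.$$

We assume this until (1.3) is proved. Set $d=2n$ and $J(x,\xi)=(\xi,-x)$. A dot denotes the full contraction of two tensors. Symmetric matrices are identified with quadratic forms, so that $A(\theta)=\theta\cdot A\theta$.

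Fix a unit vector $u\in\mathcal S(\mathbb R^n)$. Its Husimi function $\rho_0$ is the rapidly decreasing probability density such that $\langle Op_2^{AW}(G)u,u\rangle=\int G\rho_0$. Let $g_t$ be the centered Gaussian density on $\mathbb R^d$ with covariance $tI$. The function $\rho=\rho_0*g_1$ is smooth and positive, and we set

$$s=\nabla\log\rho,\qquad H=\nabla^2\log\rho,\qquad\tau=\nabla^3\log\rho.$$

The next proposition is the only place where we use that $\rho_0$ comes from a quantum state.

**Proposition 2.1.** *At every point of $\mathbb R^d$,*

$$\Sigma:=2I+4H+JHJ^T\ge0.\tag{2.1}$$

*Proof.* Fix $X$ and $\theta$. The operator $\Omega=Op_2^{AW}(g_1(\cdot-X))$ is nonnegative, its Weyl symbol is $g=g_2(\cdot-X)$, and $\langle\Omega u,u\rangle=\rho(X)$.

Let $L$ be the Weyl operator with symbol $\ell(Z)=\theta\cdot(Z-X)$. As $\ell$ is affine and $\partial_{J\theta}\ell=0$, the Weyl symbols of $\Omega L$ and $L\Omega L$ are $(\ell+i\partial_{J\theta})g$ and $(\ell^2+\partial_{J\theta}^2)g$. Moreover $\ell g=-2\partial_\theta g$ and $\ell^2g=(4\partial_\theta^2+2|\theta|^2)g$. Hence, at the point $X$,

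$$\langle\Omega Lu,u\rangle=2\partial_\theta\rho-i\partial_{J\theta}\rho,\qquad\langle\Omega Lu,Lu\rangle=2|\theta|^2\rho+4\partial_\theta^2\rho+\partial_{J\theta}^2\rho.$$

The Cauchy–Schwarz inequality $|\langle\Omega Lu,u\rangle|^2\le\langle\Omega u,u\rangle\langle\Omega Lu,Lu\rangle$, divided by $\rho^2$, reads $\Sigma(\theta)\ge0$. □

Let $X_0,N,N',\gamma,\varepsilon$ be independent random variables. Here $X_0$ has density $\rho_0$, the vectors $N,N',\gamma$ are standard Gaussian in $\mathbb R^d$, and $\varepsilon$ is a uniform sign. Set

$$X=X_0+N,\quad X'=X_0+N',\quad Y=X+2s(X),\quad Y'=X'+2s(X').\tag{2.2}$$

Then $X$ has density $\rho$, and $Y,Y'$ have the same law. Since $\rho$ is the convolution of the Wigner function with $g_2$, the definition of $Y$ is Tweedie's formula (see [E]), applied formally to the Wigner function. From now on $s,H,\tau,\Sigma$ are evaluated at $X$ unless another point is indicated.

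Differentiating $\rho=\rho_0*g_1$ gives the usual cumulant formulas:

$$s=-\mathbb E[N|X],\qquad H=\mathbb E[(N+s)^{\otimes2}|X]-I,\qquad\tau=-\mathbb E[(N+s)^{\otimes3}|X].\tag{2.3}$$

In particular $X,s,H,\tau$ have moments of all orders. The derivatives of $F$ up to order four grow at most polynomially. This justifies the integrations by parts below, which have the form

$$\mathbb E[s_i\,G(X)]=-\mathbb E[\partial_iG(X)].\tag{2.4}$$

We call a random vector $V$ *moderate* if $\mathbb E\|V\|^4\le Kn$. This property is stable under sums, under conditional expectations and under $J$. Thus $N$, $s$, $Y-X$ and $Y'-X$ are moderate. So is $\Sigma^{1/2}\gamma$, because $\mathbb E\|\Sigma^{1/2}\gamma\|^4=3\sum_i\mathbb E\,\Sigma_{ii}^2$ and $\mathbb EH_{ii}^2\le K$ by (2.3).

For real random variables, we write $f\equiv f'$ when $|\mathbb Ef-\mathbb Ef'|\le Kn$.

**Lemma 2.2.** *Let $Z$ be a random point. Let $\Theta$ be a tensor of order four which is a tensor product of moderate vectors and of factors $I,H,\tau$, with $J$ possibly applied to some of the indices. Then $d^4F(Z)\cdot\Theta\equiv0$.*

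*Proof.* By polarization, $|d^4F(Z)(V_1,\dots,V_4)|\le K\prod_i\|V_i\|$. Hölder's inequality then settles the case of four moderate vectors.

Enlarge the probability space by adding, for each factor $I$, $H$ or $\tau$, a new standard Gaussian vector $\gamma'$ and a vector $\eta$ having the conditional law of $N+s$ given $X$. These vectors are taken independent, conditionally on all the previous variables, and they are moderate. By (2.3), the factors $I$, $H$ and $\tau$ are the conditional expectations of $\gamma'^{\otimes2}$, $\eta^{\otimes2}-\gamma'^{\otimes2}$ and $-\eta^{\otimes3}$. This reduces the lemma to the first case. □

## 3. Decomposition formula.

Set $R=2I+iJ$ and define a real symmetric tensor of order three, depending only on $X_0$, by

$$m=\mathrm{Re}\big(R^{\otimes3}\,\mathbb E[\tau|X_0]\big).\tag{3.1}$$

**Proposition 3.1.** *One has*

$$\Big(F-\frac12\Delta F\Big)(X_0)\equiv\frac14F(Y)+\frac14F(Y+2\Sigma^{1/2}\gamma)+\frac12F(Y+\sqrt2\,\varepsilon Js)+\frac16\,d^3F(Y')\cdot m.\tag{3.2}$$

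*Proof.* All the terms containing $d^4F$, whether they come from Taylor's formula or from (2.4), are discarded by Lemma 2.2. Expanding at $X_0$ and averaging over $N$, we get $F(X)\equiv(F+\frac12\Delta F)(X_0)$ and $\Delta F(X)\equiv\Delta F(X_0)$. Thus

$$\Big(F-\frac12\Delta F\Big)(X_0)\equiv(F-\Delta F)(X).\tag{3.3}$$

Write $F''=d^2F(X)$, $T=d^3F(X)$ and $T^J(p_1,p_2,p_3)=T(p_1,Jp_2,Jp_3)$. Let $T'$ be $T$ or $T^J$, with its indices in any order. By (2.4), summing over repeated indices,

$$T'_{ijk}s_iH_{jk}\equiv-T'\cdot\tau,\qquad T'_{ijk}s_is_js_k\equiv-T'_{ijk}(H_{ij}s_k+H_{ik}s_j)\equiv2T'\cdot\tau.\tag{3.4}$$

Likewise $T_{ijj}s_i\equiv0$ and $\nabla F(X)\cdot s\equiv-\Delta F(X)$. Taylor's formula at $X$ therefore gives

$$F(Y)\equiv F(X)-2\Delta F(X)+2F''(s)+\frac83T\cdot\tau.\tag{3.5}$$

Set $\Theta=\Sigma+Js\otimes Js$. With $D=H+s\otimes s=\nabla^2\rho/\rho$, we have

$$\Theta=2I-4s\otimes s+4D+JDJ^T.$$

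Two integrations by parts show that $F''\cdot D\equiv0$ and $F''\cdot JDJ^T\equiv0$. Hence $\frac12F''\cdot\Theta\equiv\Delta F(X)-2F''(s)$. On the other hand, (2.1) and (3.4) give

$$T\cdot(s\otimes\Theta)\equiv4T\cdot(s\otimes H)+T^J\cdot(s\otimes H)+T^J(s,s,s)\equiv-4T\cdot\tau+T^J\cdot\tau.$$

Expanding $d^2F(Y)$ at $X$, we obtain

$$\frac12d^2F(Y)\cdot\Theta\equiv\frac12F''\cdot\Theta+T\cdot(s\otimes\Theta)\equiv\Delta F(X)-2F''(s)-4T\cdot\tau+T^J\cdot\tau.\tag{3.6}$$

Since $T$ and $\tau$ are symmetric, $T\cdot\mathrm{Re}(R^{\otimes3}\tau)=8T\cdot\tau-6T^J\cdot\tau$. Adding (3.5) and (3.6) thus yields

$$(F-\Delta F)(X)\equiv F(Y)+\frac12d^2F(Y)\cdot\Theta+\frac16T\cdot\mathrm{Re}(R^{\otimes3}\tau).\tag{3.7}$$

Expanding at $Y$ and averaging over $\gamma$ and $\varepsilon$, we see that the first three terms on the right of (3.2) have a sum $\equiv F(Y)+\frac12d^2F(Y)\cdot\Theta$.

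In the last term of (3.7), $T$ may be replaced by $d^3F(Y')$, because $Y'-X$ is moderate. As $Y'$ is a function of $(X_0,N')$, we may then average $\tau$ over $N$, which produces $m$. Together with (3.3), this proves (3.2). □

## 4. Estimates for the cubic term.

For a matrix $A\ge0$ we write $|p|_A=A(p)^{1/2}$.

**Lemma 4.1.** *Let $Z\in\mathbb R^d$ and $b=F(Z)^{1/4}$. There is a symmetric matrix $A\ge b^2d^{-1/2}I$ such that, for all $p$,*

$$A(p)\le K\big(F(Z)+F(Z+p)+\|p\|^4\big),\tag{4.1}$$

*and such that $T=d^3F(Z)$ satisfies, for all $p_1,p_2,p_3$,*

$$|T(p_1,p_2,p_3)|\le K\sum_{i=1}^3|p_i|_A\prod_{j\ne i}\|p_j\|+Kb\prod_{j=1}^3\|p_j\|.\tag{4.2}$$

*Proof.* Write $F''=d^2F(Z)$. For $p\ne0$, let $\varphi(t)=F(Z+tp)\ge0$ and let $\psi$ be its Taylor polynomial of degree three at $0$. Then $|\varphi(t)-\psi(t)|\le t^4\|p\|^4/24$. Optimizing over $t$ in

$$0\le\varphi(t)+\varphi(-t)\le2b^4+t^2F''(p)+t^4\|p\|^4/12$$

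gives $F''(p)\ge-b^2\|p\|^2$. Averaging over a centered Gaussian vector $p$ with covariance $C$, we get

$$F''\cdot C+\sqrt3\,b^2\Big(\sum_iC_{ii}^2\Big)^{1/2}\ge0\qquad\text{for all }C\ge0.$$

As in Maurey's factorization argument, we apply the minimax theorem to the bi-affine function $F''\cdot C+\sqrt3\,b^2\sum_i\beta_iC_{ii}$. The variables range over the compact convex sets $\{C\ge0,\ \mathrm{Tr}\,C=1\}$ and $\{\beta\in\mathbb R_+^d,\ |\beta|\le1\}$. This provides a $\beta$ such that $F''+\sqrt3\,b^2\,\mathrm{diag}\,\beta\ge0$. Set

$$A=F''+\sqrt3\,b^2\,\mathrm{diag}\,\beta+b^2d^{-1/2}I.$$

Then $A\ge b^2d^{-1/2}I$ and $F''(p)\le A(p)\le F''(p)+3b^2\|p\|^2$. Inequality (4.1) now follows from $\varphi\ge0$ and the identity

$$F''(p)=\psi''(0)=7\psi(0)+10\psi(1)-16\psi(\tfrac12)-\psi(2).$$

Next, for $t>0$,

$$2t^3\,T(p,p,p)=\psi(2t)-2\psi(t)+2\psi(-t)-\psi(-2t).$$

Since $0\le\varphi(\pm t)\le\varphi(t)+\varphi(-t)$, and similarly for $2t$, the right side is at most $K(b^4+t^2A(p)+t^4\|p\|^4)$ in absolute value. Letting $t$ decrease to $|p|_A\|p\|^{-2}+b\|p\|^{-1}$, we obtain

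$$|T(p,p,p)|\le K\big(|p|_A\|p\|^2+b\|p\|^3\big).$$

Polarization gives (4.2) when all $\|p_j\|=1$, and the general case follows by homogeneity. □

For a real symmetric tensor $m$ of order three, let $m(\theta)$ be the symmetric matrix $m(\theta,\cdot,\cdot)$. The *Gram matrix* of $m$ is the matrix $G\ge0$ defined by

$$G(\theta)=\|m(\theta)\|_{HS}^2=\sum_i|m(e_i)\theta|^2,\tag{4.3}$$

where $(e_i)$ is any orthonormal basis. The second equality uses the symmetry of $m$. The next proposition is responsible for the linear dependence on $n$.

**Proposition 4.2.** *Let $b\ge0$ and $A\ge b^2d^{-1/2}I$, and let $T$ be a real symmetric tensor satisfying (4.2). For every real symmetric tensor $m$ with Gram matrix $G$,*

$$|T\cdot m|\le K\,(d\ A\cdot G)^{1/2}.\tag{4.4}$$

*Proof.* We may assume $m\ne0$.

*Step 1: dyadic decomposition.* For $k\in\mathbb Z$, let $P_k$ be the spectral projection of $G$ for the interval $[4^k,4^{k+1})$, let $d_k$ be its rank, and let $\Pi_k=\sum_{l\ge k}P_l$. As $m(\theta)=0$ for $\theta\in\ker G$,

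$$T\cdot m=\sum_kI_k,\qquad I_k=T\cdot(\Pi_k^{\otimes3}-\Pi_{k+1}^{\otimes3})m.$$

Fix $k$ and an orthonormal basis $(e_i)_{i\le d_k}$ of the range of $P_k$. Expanding $\Pi_{k+1}=\Pi_k-P_k$ and using the symmetry of $T$ and $m$, we get $I_k=\sum_iT(e_i)\cdot B_i$, with the symmetric matrices

$$B_i=3\Pi_km(e_i)\Pi_k-\frac32\big(P_km(e_i)\Pi_k+\Pi_km(e_i)P_k\big)+P_km(e_i)P_k.$$

Set $B=(\sum_iB_i^2)^{1/2}$. By (4.3), the triangle inequality and $G(P_k\theta)\le G(\Pi_k\theta)$, we have

$$\sum_i|B_i\theta|^2\le49\,G(\Pi_k\theta),\qquad\sum_i\|B_i\|_{HS}^2\le49\sum_iG(e_i).$$

Since the square root is operator monotone, it follows that

$$B\le7G^{1/2}\Pi_k,\qquad\mathrm{Tr}\,B^2\le K4^kd_k.\tag{4.5}$$

*Step 2: factorization.* The $B_i$ vanish on $\ker B$. Set

$$L_i=\int_0^\infty e^{-tB}B_ie^{-tB}B^{1/2}\,dt,\qquad\text{so that}\qquad L_iB^{1/2}+B^{1/2}L_i^T=B_i.$$

Since $\int_0^\infty Be^{-2tB}dt\le\frac12I$, the Cauchy–Schwarz inequality gives

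$$\sum_i|L_i^T\theta|^2\le\frac12\sum_i\int_0^\infty|B_ie^{-tB}\theta|^2dt=\frac12\int_0^\infty|Be^{-tB}\theta|^2dt=\frac14B(\theta).\tag{4.6}$$

*Step 3: Gaussian representation.* Let $\zeta\in\mathbb R^{d_k}$ and $\zeta'\in\mathbb R^d$ be independent standard Gaussian vectors, and set

$$p_1=\sum_i\zeta_ie_i,\qquad p_2=B^{1/2}\zeta',\qquad p_3=\sum_i\zeta_iL_i\zeta'.$$

Then

$$\mathbb E\,T(p_1,p_2,p_3)=\sum_iT(e_i)\cdot(B^{1/2}L_i^T)=\frac12I_k.$$

The covariance of $p_1$ is $P_k$, that of $p_2$ is $B$, and that of $p_3$ is at most $B$ by (4.6).

Each coordinate $y$ of these vectors is Gaussian or bilinear in $(\zeta,\zeta')$, and so $\mathbb Ey^4\le9(\mathbb Ey^2)^2$. For such a vector $p$ with covariance at most $C$, this gives $\mathbb E\|p\|^4\le9\sum_jC_{jj}^2\le9\,\mathrm{Tr}\,C^2$. Therefore

$$\mathbb E\|p_1\|^4\le Kd_k,\qquad\mathbb E\|p_2\|^4+\mathbb E\|p_3\|^4\le K4^kd_k.$$

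By (4.2) and Hölder's inequality,

$$|I_k|\le Kd_k^{1/2}(4^kA\cdot P_k)^{1/2}+Kd_k^{1/2}(2^kA\cdot B)^{1/2}+Kb\,2^kd_k^{3/4}.$$

Using (4.5) and $2^kP_k\le G^{1/2}\Pi_k$, we obtain

$$|I_k|\le Kd_k^{1/2}\big(A\cdot2^kG^{1/2}\Pi_k\big)^{1/2}+Kb\,2^kd_k^{3/4}.\tag{4.7}$$

*Step 4: summation.* We have $\sum_kd_k\le d$. Since $\sum_{4^k\le\lambda}2^k\le2\sqrt\lambda$ for $\lambda>0$, we also have $\sum_k2^kG^{1/2}\Pi_k\le2G$. By the Cauchy–Schwarz inequality, the first terms in (4.7) have a sum at most $K(d\ A\cdot G)^{1/2}$.

For the second terms we use $d_k\le\min(d,4^{-k}\mathrm{Tr}\,G)$. Splitting the sum at $4^k=\mathrm{Tr}\,G/d$ gives two geometric series, whence

$$b\sum_k2^kd_k^{3/4}\le Kb\,d^{1/4}(\mathrm{Tr}\,G)^{1/2}\le K(d\ A\cdot G)^{1/2}.$$

The last inequality comes from $A\ge b^2d^{-1/2}I$. □

## 5. Proofs of Theorems 1.2 and 1.3.

We return to the tensor $m$ defined in (3.1). The vector

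$$V=Y+\sqrt2\,\varepsilon Js-Y'$$

is moderate. Let $\mathbb E'$ be the expectation over $(N,\varepsilon)$, with $(X_0,N')$ fixed.

**Lemma 5.1.** *Almost surely, the Gram matrix of $m$ satisfies $G\le162\,\mathbb E'[V\otimes V]$.*

*Proof.* Fix $\theta\in\mathbb R^d$ and consider, as a function of $N$,

$$f(N)=\theta\cdot\big(X+Rs(X)-Y'\big)=\theta\cdot(Y-Y')+i\,\theta\cdot Js.$$

Then $\mathbb E'|f|^2\le\mathbb E'(\theta\cdot V)^2$ and $\nabla^2f=\tau(R^T\theta,\cdot,\cdot)$. Consequently

$$m(\theta)=\mathrm{Re}\big(R\,\mathbb E'[\nabla^2f]\,R^T\big).$$

Almost surely, $f$, $\nabla f$ and $\nabla^2f$ are square integrable in $N$. Gaussian integration by parts gives $\mathbb E'[\nabla^2f]=\mathbb E'[f\,(N\otimes N-I)]$. By Bessel's inequality for the Hermite polynomials of degree two,

$$\|\mathbb E'[\nabla^2f]\|_{HS}^2\le2\,\mathbb E'|f|^2.$$

The lemma follows, because $R$ has operator norm $3$. □

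*End of the proof of Theorem 1.2.* Fix $(X_0,N')$, and let $A$ be given by Lemma 4.1 at the point $Z=Y'$. By Proposition 4.2, Lemma 5.1 and (4.1),

$$|d^3F(Y')\cdot m|^2\le Kn\,\mathbb E'A(V)\le Kn\,\mathbb E'\big[F(Y')+F(Y'+V)+\|V\|^4\big].\tag{5.1}$$

The two outer members do not involve $A$, so no measurable choice of $A$ is needed. Set

$$\mathcal E=\mathbb E\big[F(Y)+F(Y+\sqrt2\,\varepsilon Js)\big]\in[0,\infty).$$

Since $Y'$ has the law of $Y$ and $Y'+V=Y+\sqrt2\,\varepsilon Js$, inequality (5.1) gives

$$\mathbb E|d^3F(Y')\cdot m|\le K\sqrt{n(\mathcal E+n)}.$$

We insert this into Proposition 3.1 and use $F\ge0$:

$$\Big\langle Op_2^{AW}\Big(F-\frac12\Delta F\Big)u,u\Big\rangle\ge\frac14\mathcal E-K\sqrt{n(\mathcal E+n)}-Kn.$$

Whatever the value of $\mathcal E\ge0$, the right side is bounded below by $-Kn$, with a larger universal constant. This proves (1.3).

For arbitrary $h$, differentiating $e^{t\Delta}(F-t\Delta F)$ with respect to $t$ gives

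$$F=e^{\frac h4\Delta}\Big(F-\frac h4\Delta F\Big)+\int_0^{h/4}t\,e^{t\Delta}\Delta^2F\,dt.$$

The operator $Op_h^{weyl}(e^{t\Delta}\Delta^2F)$ is an average of unitary conjugates of $Op_h^{weyl}(\Delta^2F)$. The integral therefore contributes an operator of norm at most $\frac{h^2}{32}\|Op_h^{weyl}(\Delta^2F)\|$, and (1.4) follows. □

*Proof of Theorem 1.3.* Let $U_E$ be the part of $U$ formed by the $2|E|$ coordinates attached to $E$. Then

$$|d^4F_E(X)(U,U,U,U)|\le M_E\|U_E\|_{\ell^1}^4\le8|E|^3M_E\|U_E\|^4.$$

Summing over $E$ shows that $F\in\mathcal L(8M)$. The function $\Delta^2F_E$ is a sum of $4|E|^2$ derivatives of order four. Applying (1.1) in dimension $|E|$, we get

$$\|Op_h^{weyl}(\Delta^2F)\|\le\sum_E4|E|^2(1+81\pi h)^{|E|}M_E\le4Mn.$$

Thus (1.5) follows from (1.4). □

## 6. Proof of Theorem 1.4.

We use Schwinger's representation of a spin by two oscillators. One site has the phase space $\mathbb R^4$, with complex coordinates $z_k=x_k+i\xi_k$, $k=1,2$. Let $a_k=Op_h^{weyl}(z_k)/\sqrt{2h}$, let $\mathcal N=a_1^*a_1+a_2^*a_2$, and let $\sigma^\alpha$ be the Pauli matrices. The operators $\mathbf S^\alpha=\frac12a^*\sigma^\alpha a$ commute with $\mathcal N$, and they give the representation of spin $S$ on the eigenspace $\mathcal N=2S$.

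We choose

$$h=\frac1{4S+2}\le\frac14,\qquad\phi^\alpha(z)=e^{1-|z|^2}\,\bar z\cdot\sigma^\alpha z\quad(\alpha=1,2,3).$$

The vector $\phi(z)\in\mathbb R^3$ has length $|z|^2e^{1-|z|^2}\le1$.

**Lemma 6.1.** *The operator $Op_h^{weyl}(\phi^\alpha)$ commutes with $\mathcal N$ and has norm at most $1$. On the eigenspace $\mathcal N=2S$, it equals $\kappa\,\mathbf S^\alpha/(S+\frac12)$, where $0\le\log\kappa\le2h^2$.*

*Proof.* Mehler's formula reads

$$Op_h^{weyl}\big(e^{-t|z_k|^2}\big)=\frac1{1+th}\Big(\frac{1-th}{1+th}\Big)^{a_k^*a_k}.$$

Differentiating at $t=1$, we obtain, for $\alpha=3$,

$$Op_h^{weyl}(\phi^\alpha)=\frac{4he}{(1-h^2)^2}\Big(\frac{1-h}{1+h}\Big)^{\mathcal N+1}\mathbf S^\alpha.\tag{6.1}$$

The same formula holds for $\alpha=1,2$, by covariance of the Weyl calculus under unitary changes of $(z_1,z_2)$.

On the eigenspace $\mathcal N=l$, the norm of $\mathbf S^\alpha$ is $l/2$. Since $\frac{1-h}{1+h}\le e^{-2h}$ and $2hl\,e^{1-2hl}\le1$, the operator (6.1) has norm at most $(1-h)^{-1}(1+h)^{-3}\le1$.

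For $l=2S$ we have $l+1=1/(2h)$ and $4h=1/(S+\frac12)$. Hence the last claim holds with

$$\log\kappa=1-2\log(1-h^2)+\frac1{2h}\log\frac{1-h}{1+h}=\sum_{k\ge1}\Big(\frac2k-\frac1{2k+1}\Big)h^{2k}\in[0,2h^2].\qquad\square$$

*Proof of (i).* On $(\mathbb R^4)^n$, set $\phi^a=\prod_{j\in E_a}\phi^{\alpha_j}(z^{(j)})$ and $F=\sum_ac_a\phi^a$. As $\mathcal H$ is affine in each $\omega_j$, its minimum on the product of the unit balls equals $\min\mathcal H$. Thus $F\ge\min\mathcal H$.

The $\phi^\alpha$ are fixed Schwartz functions bounded by $1$. By the Leibniz formula,

$$|d^4\phi^a(U,U,U,U)|\le K\Big(\sum_{j\in E_a}|U^{(j)}|\Big)^4\le K|a|^3\sum_{j\in E_a}\|U^{(j)}\|^4,$$

so that $F\in\mathcal L(KM)$.

The function $\Delta^2\phi^a$ is a sum of $|a|^2$ tensor products, each having at most two differentiated factors. The Weyl operator of such a factor has norm at most $K$, since its Fourier transform is integrable. The other factors give contractions, by Lemma 6.1. As $\sum_a|a|^4|c_a|\le Mn$, it follows that $\|Op_h^{weyl}(\Delta^2F)\|\le KMn$.

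We apply (1.4) in dimension $2n$ and restrict it to the subspace where $\mathcal N=2S$ at each site. This gives

$$\mathcal H(\kappa\widehat\omega)\ge\min\mathcal H-KMnh^2.$$

Finally, $\kappa^{|a|}\widehat\omega^a$ is a contraction, so it differs from $\widehat\omega^a$ by at most $1-\kappa^{-|a|}\le2|a|h^2$ in norm. Thus $\mathcal H(\kappa\widehat\omega)-\mathcal H(\widehat\omega)$ has norm at most $2Mnh^2$, and (1.6) is proved.

*Proof of (ii).* Let $\Gamma$ be the group. For real coefficients with $\sum_a|a|^4|c_a|\le1$, set

$$\mathcal H_c=\frac n{|\Gamma|}\sum_{g\in\Gamma}\sum_ac_a\,\omega^a\circ g.$$

By transitivity, a given site occurs in $\omega^a\circ g$ for a proportion $|a|/n$ of the elements $g$. Hence (i) applies to $\mathcal H_c$ with $M\le1$. Taking the trace against $\varrho$ and dividing by $n$, we get

$$\min_\mu\sum_ac_a\Big(\int\omega^ad\mu-\mathrm{Tr}(\varrho\,\widehat\omega^a)\Big)\le\frac K{S^2},$$

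where $\mu$ runs over the invariant probability measures. By the minimax theorem, a single $\mu$ satisfies this inequality for all admissible $c$. Choosing $c$ with only one nonzero coefficient, equal to $\pm|a|^{-4}$, gives (1.7). □

## 7. Proof of Proposition 1.5.

For a real polynomial $f$ of degree two, the expansion of the Weyl composition is finite and gives

$$Op_h^{weyl}(f^2)=Op_h^{weyl}(f)^2+\frac{h^2}4\mathrm{Tr}\big(f_{xx}f_{\xi\xi}-f_{x\xi}f_{x\xi}\big).\tag{7.1}$$

*(i)* Take $F=\sum_jx_j^2\xi_j^2$, for which $M\le K$ in Theorem 1.3. By (7.1),

$$Op_h^{weyl}(F)=\sum_jOp_h^{weyl}(x_j\xi_j)^2-\frac{nh^2}4.$$

The generator of dilations has spectrum $\mathbb R$. Hence the greatest lower bound of $Op_h^{weyl}(F)$ is exactly $-nh^2/4$.

*(ii)* For even $n$, take $\mathcal H=\sum_{j\le n/2}\omega_{2j-1}\cdot\omega_{2j}$. Then $\min\mathcal H=-n/2$, while the lowest eigenvalue of $\mathcal H(\mathbf S/(S+c))$ is

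$$-\frac n2\,\frac{S(S+1)}{(S+c)^2}=-\frac n2\Big(1+\frac{1-2c}S+O(S^{-2})\Big).$$

*(iii)* Let $r=\lfloor n/3\rfloor$ and $1\le p\le r$. There are $r\times r$ matrices $C_1,\dots,C_p$, with entries $\pm r^{-1/2}$, such that $\sum_kt_kC_k$ has operator norm at most $9|t|$ for all $t\in\mathbb R^p$.

To see this, we use the classical choice of random signs. For fixed unit vectors $t,y,z$, Hoeffding's inequality bounds the probability that $|\sum_kt_k\,y\cdot C_kz|>9/2$ by $2e^{-81r/8}$. Each of the three unit spheres has a $\frac16$-net with at most $13^r$ points, and $2\cdot13^{3r}e^{-81r/8}<1$. Finally, the norm of a trilinear form is at most twice its maximum on these nets.

Set

$$B_k=\begin{pmatrix}0&C_k\\C_k^T&0\end{pmatrix},\qquad Q(t)=I-ip^{-1/2}\sum_kt_kB_k.$$

Then $\mathrm{Tr}\,B_k^2=2r$, and a product of an odd number of the $B_k$ has trace zero. We use the variables $(t,x)\in\mathbb R^p\times\mathbb R^{2r}$, with dual variables $(\eta,\xi)$; the remaining $n-p-2r$ variables play no role. For $0<\lambda\le1$, let

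$$f_k=\sqrt p\,\eta_k-\frac12B_k(x)+\frac\lambda2B_k(\xi),\qquad F=\sum_{k\le p}f_k^2.$$

The homogeneous part of degree four of $F$ lies between $0$ and $\frac{81}4(|x|^2+|\xi|^2)^2$. Thus $|d^4F(U,U,U,U)|\le K|U|^4$.

Let $u$ be the normalized multiple of $\exp(-\frac12|t|^2-\frac12x\cdot Q(t)x)$. Then $|u|^2$ is the Gaussian density with covariance $\frac12I$, and

$$Op_1^{weyl}(f_k)u=\Big(i\sqrt p\,t_k+\frac\lambda2\big(\mathrm{Tr}(B_kQ)-x\cdot QB_kQx\big)\Big)u.$$

For fixed $t$, the mean value of $x\cdot QB_kQx$ is $\frac12\mathrm{Tr}(B_kQ^2)$. This equals $\mathrm{Tr}(B_kQ)$, because the odd traces vanish. The variance is

$$\frac12\|QB_kQ\|_{HS}^2\le r\big(1+81|t|^2/p\big)^2.$$

Averaging over $t$, we get $\|Op_1^{weyl}(f_k)u\|_{L^2}^2\le p/2+K_0\lambda^2r$, with a universal $K_0\ge1$. By (7.1),

$$\langle Op_1^{weyl}(F)u,u\rangle\le p\Big(\frac p2+K_0\lambda^2r-\frac{\lambda r}2\Big).$$

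Choose $\lambda=1/(4K_0)$ and $p=\lfloor\lambda r/4\rfloor$. The right side is then at most $-\lambda pr/8$, which is at most $-cn^2$ for large $n$. Dividing $F$ by a universal constant completes the proof. □
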